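\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\sH}{\mathscr H}
\newcommand{\one}{\mathbf 1}
\newcommand{\Al}{\textup{\textsf{A}}}
\newcommand{\Sy}{\textup{\textsf{S}}}

\begin{document}
\title[Symmetry of the largest characters]
{Symmetry of the largest characters of the symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest character degrees of $\Al_n$ and $\Sy_n$ differ
for infinitely many $n$ and agree for infinitely many $n$. In fact both
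cases occur in every interval $[N,N+3\sqrt N]$ with $N$ large. This
addresses a problem of Z.~Halasi, C.~Hannusch and H.\,N.~Nguyen. For a set
of $n$ meeting every such interval, the character of largest degree of
$\Sy_n$ is unique, and we determine it exactly in polynomial time. We also
prove the conjecture of V.~Duzhin and E.~Smirnov-Maltsev on the shape of
the largest characters and the conjecture of D.\,A.~Craven on the ratios of
the largest degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $b(G)$ be the largest degree of an irreducible complex character of a
finite group $G$. The irreducible characters $\chi_\la$ of $\Sy_n$ are
labelled by the partitions $\la$ of $n$, and we call $\la$ \emph{maximal}
if $\chi_\la(1)=b(\Sy_n)$. The problem of finding $b(\Sy_n)$ was posed in
1954 in~\cite{BMSW}. Exact values have come from computer searches, such
as~\cite{McKay} for $n\le75$ and~\cite{VP} for $n\le130$, and the current
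table ends at $n=153$, see~\cite{PS}. On the asymptotic side, Logan and
Shepp~\cite{LS} and Vershik and Kerov~\cite{VK} found the limit shape of
the maximal partitions, and Aggarwal and Elboim~\cite{AE} recently proved
that
\[
b(\Sy_n)=\sqrt{n!}\,\exp\big(-\mathfrak d\sqrt n+O(\sqrt n/\log n)\big)
\]
for some constant $\mathfrak d>0$.

Such estimates cannot detect whether a maximal partition is
self-conjugate, which is what matters for the alternating group. In their
work on a question of Isaacs and of Larsen, Malle and Tiep, Halasi,
Hannusch and Nguyen~\cite{HHN} proved that
$b(\Sy_n)/2<b(\Al_n)\le b(\Sy_n)$ and asked for which $n$ equality holds.
To our knowledge, neither equality nor strict inequality has been shown to
occur infinitely often. We prove that both do.

\begin{theorem}\label{main1}
\begin{enumerate}
\item For every integer $N\ge2$ there is an integer $n$ with
$N\le n<N+\sqrt{2N}$ and $b(\Al_n)<b(\Sy_n)$.
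\item There is $c>0$ such that, for all large $N$, at least
$cN^{1/4}(\log N)^{-11}$ integers $n$ with $N\le n\le N+3\sqrt N$ satisfy
$b(\Al_n)=b(\Sy_n)$.
\end{enumerate}
\end{theorem}

The first part comes from an exact description of infinitely many maximal
partitions. Call $n$ \emph{extremal} if, for some $T>0$, the sequence
$T^m b(\Sy_m)/m!$, $m\ge0$, takes its largest value at $m=n$. By McKay's
table, the first positive extremal integers are $1,3,6,8,10,12,17,23$.

\begin{theorem}\label{main2}
\begin{enumerate}
\item Every interval $[N,N+\sqrt{2N})$ with $N$ a positive integer contains
an extremal integer. An extremal integer has exactly one maximal partition,
and it is self-conjugate. Each of these partitions is obtained from the
previous one by adding nodes in distinct rows and distinct columns.
\item In time polynomial in $n$ one can decide whether $n$ is extremal and,
if so, find $b(\Sy_n)$ and its partition. For every $n$ one can find in
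polynomial time a partition $\la$ of $n$ with
$\chi_\la(1)\ge cn^{-1/8}b(\Sy_n)$, where $c>0$ is absolute.
\item For every $n$, all maximal partitions of $n$ can be found in time
$\exp(O(n^{1/3}\log^{4/3}n))$.
\end{enumerate}
\end{theorem}

For general $n$, the maximal partitions are self-conjugate up to one layer
of nodes. Below, $\ol\la$ is the conjugate of $\la$, $\om_\la$ is the
boundary of the rotated diagram, and $\Omega_{\sqrt n}$ is the limit shape
of area $n$; see Section~\ref{prelim}.

\begin{theorem}\label{main3}
Let $\la$ be a maximal partition of $n\ge2$.
\begin{enumerate}
\item We have $|\la_i-\ol\la_i|\le1$ for all $i$, and the nodes of $\la$
outside $\ol\la$ all lie on the same side of the main diagonal.
\item We have $\sup_x|\om_\la(x)-\Omega_{\sqrt n}(x)|=O(\log^2n)$.
\end{enumerate}
\end{theorem}

Part (1) is the conjecture of Duzhin and Smirnov-Maltsev~\cite{DS}, who
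proved that its first assertion implies its second. Our last result
concerns the distinct character degrees $b_1>b_2>\cdots$ of $\Sy_n$.

\begin{theorem}\label{main4}
\begin{enumerate}
\item For fixed $m$, the ratios $b_m/b_1$ and $b(\Al_n)/b(\Sy_n)$ are both
$1-O(n^{-1/6}\log^3n)$.
\item The multiplicity of $b_1$ is at most $\exp(O(n^{1/3}\log^{4/3}n))$.
\end{enumerate}
\end{theorem}

Part (1) proves Craven's conjecture \cite[Conjecture~4.2]{Craven} that
$b_m/b_1\to1$. Part (2) shows that the multiplicity is $e^{o(\sqrt n)}$,
which Pak and Soskin \cite[\S4]{PS} list as open. We do not obtain a
description of all $n$ with $b(\Al_n)=b(\Sy_n)$, nor the density of this
set, and our polynomial-time algorithm is exact only for extremal $n$.

Here is an outline of the method. The logarithm of the hook-length product
is a quadratic function of the lengths of the diagonals, with negative
cross terms. We let the size vary and subtract a multiple of it. The
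minimizers are then nested. As conjugation preserves minimizers, they are
self-conjugate. For the equality $b(\Al_n)=b(\Sy_n)$ we use parity: a
self-conjugate partition of $n$ has a main diagonal of length congruent to
$n$ modulo $2$. Near a suitable minimizer, changing this length costs more
than adding an odd number of nodes elsewhere.

Several ingredients have earlier sources. Our quadratic function is a
lattice form of the hook integral of~\cite{LS,VK}. The weak form of
inequality~\eqref{submod} is due to Bj\"orner~\cite{Bjorner}, and the
nestedness of minimizers of submodular functions goes back to
Topkis~\cite{Topkis}. Unions, intersections and averages of diagrams were
applied to the largest Littlewood--Richardson coefficients
in~\cite{PPY,PS}. From analysis we borrow polarization~\cite{BT}, the
comparison of a minimizer with its translates as in~\cite{CSV}, and the
passage from a nearly constant potential to a $\log^2$ discrepancy bound as
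in~\cite{Blatt}. The deformation in Section~\ref{sec4} extends the
operations $\la_{up}$ and $\la_{dn}$ of~\cite{HHN}.

Section~\ref{prelim} fixes notation, and Section~\ref{energy} introduces
the quadratic function and its minimizers. Theorem~\ref{main3} is proved in
Section~\ref{sec3}, Theorems~\ref{main1} and~\ref{main2} in
Section~\ref{sec12}, and Theorem~\ref{main4} in Section~\ref{sec4}.

\section{Preliminaries}\label{prelim}

Throughout, $c$ and $C$ are positive absolute constants that may change
from line to line, $t$ is a real parameter, and $T=e^t$.

Let $H(\la)$ be the product of the hook lengths of a partition $\la$ of
$n$, so that $\chi_\la(1)=n!/H(\la)$. Since $\chi_\la(1)^2\le n!$, we have
\begin{equation}\label{trivial}
\log H(\la)\ge\tfrac12\log n!\ge\tfrac n2\log\tfrac ne .
\end{equation}
For $n\ge2$, the restriction of $\chi_\la$ to $\Al_n$ is irreducible if and
only if $\la\ne\ol\la$. Hence $b(\Al_n)<b(\Sy_n)$ if and only if every
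maximal partition of $n$ is self-conjugate.

The node in row $i$ and column $j$ has \emph{content} $j-i$. We identify
$\la$ with the function $h_\la$ that counts its nodes of each content. Let
$\sH$ be the set of all finitely supported functions
$h\colon\ZZ\to\ZZ_{\ge0}$. For $h\in\sH$ put
\[
|h|=\sum_xh(x),\qquad \om_h(x)=2h(x)+|x|,\qquad
\rho_h=\tfrac12\nabla^2\om_h,
\]
where $\nabla^2f(x)=f(x+1)-2f(x)+f(x-1)$. We call $\om_h$ the
\emph{profile} of $h$ and extend it to $\RR$ by linear interpolation. The
profiles of partitions are exactly the functions on $\ZZ$ that have
increments $\pm1$ and equal $|x|$ for large $|x|$. Inclusion of diagrams is
the pointwise order, and conjugation is the reflection $x\mapsto-x$. Adding
an infinite first column to $\mu$ shows that
\begin{equation}\label{strip}
\la_i\le\mu_i+1\ \text{ for all } i
\iff \om_\la(x)\le\om_\mu(x-1)+1\ \text{ for all } x .
\end{equation}

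Put $p_i=\la_i-i+1$ for $i\ge1$. The $p_i$ are the integers $x$ with
$\om_\la(x)<\om_\la(x-1)$. The function $\rho_\la$ equals $1$ at the
contents of the addable nodes, $-1$ at those of the removable nodes, and
$0$ elsewhere. Its nonzero values alternate. For every large $k$,
\begin{equation}\label{rho}
\rho_\la=\one_{\{-k\}}+\sum_{i\le k}(\one_{\{p_i\}}-\one_{\{p_i-1\}}).
\end{equation}
If $\mu$ is obtained from $\la$ by adding a node of content $x$, the hook
lengths in the row and column of that node telescope to Kerov's
formula~\cite{Kerov}
\begin{equation}\label{kerov}
\log H(\mu)-\log H(\la)=\sum_{y\ne x}\rho_\la(y)\log|x-y| .
\end{equation}

The limit shape is $\Omega_T(x)=|x|$ for $|x|\ge2T$ and
\[
\Omega_T(x)=\frac2\pi\Big(x\arcsin\frac{x}{2T}+\sqrt{4T^2-x^2}\Big)
\qquad\text{for } |x|\le2T.
\]
It satisfies $\frac12\int(\Omega_T-|x|)\,dx=T^2$ and $\Omega_T\ge4T/\pi$.
For $0\le x\le2T$ we have $x/(\pi T)\le\Omega_T'(x)\le x/(2T)$. As
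$\frac12\Omega_T''$ is the arcsine density on $[-2T,2T]$, the function
\[
\Psi_T(x):=\frac12\int\Omega_T''(y)\log|x-y|\,dy-t
\]
vanishes for $|x|\le2T$ and equals $\operatorname{arccosh}(|x|/2T)$
otherwise.

Finally, let $w$ be a compactly supported Lipschitz function on $\RR$ such
that $w''$ is a finite measure. Put
\[
\cA w=\log|\cdot|*w''=\frac{d}{dx}\,\mathrm{p.v.}\!\int\frac{w(y)}{x-y}\,dy ,
\]
which is $\pi$ times the half-Laplacian of $w$. Let $K=[a-r,a+r]$ and
$x_0=a+r\cos\theta_0$ with $0<\theta_0<\pi$. The Green formula of M.~Riesz
(see~\cite{Bucur}; it extends from smooth $w$ by mollification) reads
\begin{equation}\label{green}
w(x_0)=\frac1{\pi^2}\int_KG(y)\,\cA w(y)\,dy+\int_{\RR\setminus K}w\,dP,
\end{equation}
where $P$ is a probability measure and, for $0\le\theta\le\pi$,
\[
G(a+r\cos\theta)=\log\left|
\frac{\sin\frac12(\theta+\theta_0)}{\sin\frac12(\theta-\theta_0)}\right| .
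\]
The function $G$ is nonnegative, decreases on each side of $x_0$, and
satisfies $e^{G(y)}\le|K|/|y-x_0|$. So for $s>0$ the set $\{G>s\}$ is an
interval of length at most $2|K|e^{-s}$.

\section{An energy on partitions}\label{energy}

Define $L(0)=-1$ and $L(x)=\log|x|$ for nonzero $x\in\ZZ$. Put $J(0)=0$ and
$J(x)=-\nabla^2L(x)$ for $x\ne0$. Thus
\[
J(\pm1)=1-\log2,\qquad J(x)=\log\frac{x^2}{x^2-1}\quad(|x|\ge2).
\]
For $x\ge1$ the function $J$ is strictly decreasing and lies between
$1/(4x^2)$ and $2/x^2$. The tail $\sum_{x\ge k}J(x)$ equals $1$ for $k=1$
and $\log\frac k{k-1}$ for $k\ge2$. For bounded $f$ put
\[
\cL f(x)=\sum_yJ(x-y)\big(f(x)-f(y)\big)=(\nabla^2L*f)(x).
\]
If $f$ is constant near $+\infty$ and near $-\infty$, summation by parts
gives $\cL f=L*\nabla^2f$. With $\langle f,g\rangle=\sum_xf(x)g(x)$, define
for finitely supported $h$
\[
E(h)=\tfrac12\langle h,\cL h\rangle+\langle L,h\rangle,\qquad
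E_t(h)=E(h)-t\sum_xh(x).
\]
The gradient of $E_t$ at $h$ is $\Phi_h:=\cL h+L-t=L*\rho_h-t$, so that
\begin{equation}\label{taylor}
E_t(h+u)-E_t(h)=\langle u,\Phi_h\rangle+\tfrac12\langle u,\cL u\rangle .
\end{equation}

\begin{lemma}\label{hook}
For every partition $\la$ we have $E(\la)=\log H(\la)$.
\end{lemma}
\begin{proof}
Both sides vanish on the empty partition. By~\eqref{taylor}, adding a node
of content $x$ increases $E$ by $(L*\rho_\la)(x)+1$. Since $\rho_\la(x)=1$
and $L(0)=-1$, this is the right side of~\eqref{kerov}.
\end{proof}

Nearly all our comparisons are instances of the next lemma.

\begin{lemma}\label{exchange}
Let $f,g\in\sH$, let $\tau(x)=\pm x+a$ with $a\in\ZZ$, let $s\in\ZZ$, and
put $D=\frac12(\om_g\circ\tau+s-\om_f)$. Let $u$ be finitely supported.
\begin{enumerate}
\item We have
\[
E_t(f+u)+E_t(g-u\circ\tau^{-1})-E_t(f)-E_t(g)=\langle u,\cL(u-D)\rangle .
\]
If $u=D\one_S$ for a finite set $S$, this equals
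$\sum_{x\in S,\,y\notin S}J(x-y)D(x)D(y)$.
\item If $f=g$, $\tau$ is a reflection and $v=u-u\circ\tau$, then
$E(f+v)-E(f)=\langle u,\cL(v-D)\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $D$ is constant near $+\infty$ and near $-\infty$, and
$\nabla^2D=\rho_g\circ\tau-\rho_f$. Hence $\cL D=\Phi_g\circ\tau-\Phi_f$.
Both parts now follow from~\eqref{taylor}. In (2) we also use that $\cL v$
is antisymmetric under $\tau$, so
$\frac12\langle v,\cL v\rangle=\langle u,\cL v\rangle$.
\end{proof}

Write $f\wedge g$ and $f\vee g$ for the pointwise minimum and maximum, and
$D_\pm=\max(\pm D,0)$. Taking $\tau$ to be the identity, $D=g-f$ and
$S=\{D<0\}$, we get
\begin{equation}\label{submod}
E_t(f)+E_t(g)-E_t(f\wedge g)-E_t(f\vee g)
=\sum_{x,y}J(x-y)D_+(x)D_-(y)\ge0 .
\end{equation}

A \emph{ground state} at $t$ is a minimizer of $E_t$ on the whole of $\sH$.
The \emph{excess} of $h\in\sH$ is $\Delta_t(h)=E_t(h)-\min_{\sH}E_t$.

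\begin{lemma}\label{compare}
Ground states exist for every $t$, and they are partitions. Let $f$ and $g$
be ground states at $t$ and $t'\ge t$.
\begin{enumerate}
\item Either $f\le g$, or $t=t'$ and $g\le f$.
\item If $f,g$ are supported in $[-r,r]$, $r\in\ZZ$, and $t'-t<1/(2r+1)$,
then $g$ has at most one node outside $f$ in each row and each column.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $B=\sum_x(1+t-L(x))_+$ and $Y=\lceil4B\rceil+1$. If $h\in\sH$ has
maximum $M=h(x_0)$, then $E_t(h)\ge\frac12\langle h,\cL h\rangle+|h|-BM$.
If $h\ge M/2$ at the $Y$ integers following $x_0$, then $BM\le|h|/2$.
Otherwise $\frac12\langle h,\cL h\rangle\ge J(Y)M^2/8$. In both cases
$E_t(h)-|h|/2$ is bounded below in terms of $t$. As $L(x)\to\infty$, the
sublevel sets of $E_t$ are finite, so ground states exist.

In Lemma~\ref{exchange}(1), suppose that $u=D\one_S$ and that $f+u$ and
$g-u\circ\tau^{-1}$ lie in $\sH$. Minimality of $f$ and $g$ gives
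\begin{equation}\label{minimal}
0\le\sum_{x\in S}D(x)\Big(t'-t+\sum_{y\notin S}J(x-y)D(y)\Big).
\end{equation}
First take $D=g-f$ and $S=\{D<0\}$. If $S$ is nonempty, \eqref{minimal}
forces $t=t'$ and $D=0$ outside $S$. This proves (1).

Next take $\tau(x)=x+1$ and $s=-1$, so that
$D(x)=g(x+1)-f(x)-\one_{x<0}$, and let $S=\{D>0\}$. Both competitors lie in
$\sH$. We have $S\subset(-\infty,r-1]$ and $D(y)=-1$ for $y\le-r-2$. So the
inner sum in~\eqref{minimal} is at most $-1/(2r+1)$, and under the
hypothesis of (2) the set $S$ is empty. Together with the mirror image of
this argument, we get $\om_g(x)\le\om_f(x\pm1)+1$ for all $x$. For $f=g$
this says that $f$ is a partition, since the increments of $\om_f$ are odd.
In general it gives (2), by~\eqref{strip}.
\end{proof}

\begin{proposition}\label{ground}
The ground states are the maximal partitions of the extremal integers, and
Theorem~\ref{main2}(1) holds.
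\end{proposition}
\begin{proof}
The first claim follows from Lemmas~\ref{hook} and~\ref{compare}. By
Lemma~\ref{compare}(1), the ground states form a chain under inclusion. So
an extremal integer has only one maximal partition, which must equal its
conjugate.

The extremal integers are the $m$ for which $(m,\log(m!/b(\Sy_m)))$ lies on
the lower convex hull of all these points. By~\eqref{trivial} this hull has
infinitely many edges. Let $n^-<N\le n^+$ be consecutive extremal integers,
with partitions $\alpha\subset\beta$. They lie on a common edge, so
$\alpha$ and $\beta$ are ground states at the same $t$. By
Lemma~\ref{compare}(2), the $r=n^+-n^-$ nodes of $\beta\setminus\alpha$ lie
in distinct rows and columns, so each is removable from $\beta$. Thus
$\beta$ has at least $r$ distinct parts, and $r(r+1)/2\le n^-+r$. It follows
that $r-1\le\sqrt{2n^-}$ and $n^+<N+\sqrt{2N}$.
\end{proof}

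\begin{lemma}\label{interpolate}
Let $\alpha\subset\beta$ be ground states at $t$ with
$|\alpha|<n\le|\beta|$. Add to $\alpha$ the $n-|\alpha|$ nodes of
$\beta\setminus\alpha$ with the largest contents. The resulting partition
has excess at most $\frac18\log n+C$.

Consequently, for every large $n$ there is a $t$ with $eT^2\ge n$ such that
all maximal partitions $\la$ of $n$ satisfy $\Delta_t(\la)\le t$.
\end{lemma}
\begin{proof}
As above, $\beta\setminus\alpha$ consists of $r\le\sqrt{2n}+1$ removable
nodes of $\beta$. Their contents differ pairwise by at least $2$. Let $A_1$
be the set of contents of the added nodes and $A_2$ that of the others. By
\eqref{submod}, the excesses of $\alpha+\one_{A_1}$ and $\alpha+\one_{A_2}$
add up to
\[
\sum_{x\in A_1,\,y\in A_2}J(x-y)\le\sum_{j\le r}jJ(2j)\le\tfrac14\log r+C .
\]
This proves the first claim. The maximal partitions of $n$ have the least
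excess among the partitions of $n$. Finally, $E_t(\beta)\le E_t(0)=0$
and~\eqref{trivial} give $n\le|\beta|\le eT^2$.
\end{proof}

\section{Theorem \ref{main3}}\label{sec3}

\begin{lemma}\label{reflect}
Let $\la$ be a maximal partition and $\om=\om_\la$.
\begin{enumerate}
\item For all integers $a,r>0$ we have $\om(a+r)\ge\om(a-r)$.
\item The differences $\om(r)-\om(-r)$, $r>0$, do not take both signs.
\item For all $x\in\ZZ$ we have $|\om(1-x)-\om(x)|=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a\ge0$, $\tau(x)=2a-x$ and $D=\frac12(\om\circ\tau-\om)$. Put
$u=D_+\one_{x>a}$, $u^*=D_-\one_{x>a}$ and $v=u-u\circ\tau$. The profile of
$\la+v$ is $\om\vee(\om\circ\tau)$ for $x\ge a$ and
$\om\wedge(\om\circ\tau)$ for $x\le a$. So $\la+v$ is a partition of the
same size. Since $v-D=u^*-u^*\circ\tau$, Lemma~\ref{exchange}(2) gives
\[
E(\la+v)-E(\la)=-\sum_{x,y>a}u(x)u^*(y)\big(J(x-y)-J(x+y-2a)\big).
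\]
The supports of $u$ and $u^*$ are disjoint, so this is negative unless
$u=0$ or $u^*=0$. For $a=0$ we obtain (2). For $a>0$ we have $u^*(x)=a$ for
large $x$, so $u=0$, which is (1).

For (3), take $\tau(x)=1-x$ and again $D=\frac12(\om\circ\tau-\om)$. Then
$D\circ\tau=-D$, the values of $D$ lie in $\frac12+\ZZ$, and $|D|=\frac12$
at $0$, at $1$ and for large $|x|$. Suppose that $M=\max D\ge\frac32$. Let
$Z$ be one of the half-lines $\{x\ge1\}$, $\{x\le0\}$ on which $M$ is
attained. Let $u$ be the indicator function of $\{x\in Z:D(x)=M\}$, and let
$v=u-u\circ\tau$. The profile of $\la+v$ is $\om\vee(\om\circ\tau-2M+2)$ on
$Z$ and $\om\wedge(\om\circ\tau+2M-2)$ on $\tau Z$. It agrees with $\om$ at
$0$, at $1$ and for large $|x|$. So $\la+v$ is again a partition of the
same size.

The function $W=D-v$ is antisymmetric. Its maximum on $Z$ is $M-1>0$, and
it is attained at every $x$ in the support of $u$. For such $x$,
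\[
\cL W(x)=\sum_{y\in Z}\Big[\big(J(x-y)-J(x-\tau y)\big)\big(W(x)-W(y)\big)
+2J(x-\tau y)W(x)\Big]>0 .
\]
Hence $E(\la+v)-E(\la)=-\langle u,\cL W\rangle<0$, a contradiction.
\end{proof}

The next result uses the fact that ground states minimize $E_t$ on all of
$\sH$, so that our competitors need not be partitions.

\begin{proposition}\label{rigid}
Let $t$ be large and let $\la$ be a partition with $\Delta_t(\la)\le t$.
Then
\[
\sup_\RR|\om_\la-\Omega_T|\le Ct^2,\qquad
\la_1,\ol\la_1\le2T+CT^{1/3}t^2,\qquad |\la|=T^2+O(Tt^2).
\]
\end{proposition}
\begin{proof}
From $E_t(\la)\le t$ and~\eqref{trivial} we get $|\la|\le3T^2$. All points
and intervals below lie in $[-3T^2,3T^2]$. Put $K_\la=[-\ol\la_1,\la_1]$,
$w=\frac12(\om_\la-\Omega_T)$ and
\begin{equation}\label{Psi}
\Psi(x)=\sum_y\rho_\la(y)\log|x-y|-t,\qquad\text{so that}\quad
\cA w=\Psi-\Psi_T .
\end{equation}
As $\rho_\la$ alternates,
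$|\Psi(x)|\le C(t+|\log\operatorname{dist}(x,\ZZ)|)$. Therefore
\begin{equation}\label{short}
\int_I|\Psi|\le Ct|I|^{1/2}\qquad\text{for intervals $I$ with }|I|\le2 .
\end{equation}
We claim that
\begin{equation}\label{flat}
\int_I\Psi\ge-Ct\ \text{ for all intervals } I,\qquad
\int_I\Psi\le Ct\ \text{ for intervals } I\subset K_\la .
\end{equation}

Let $I_0=\{a,\dots,a'\}$ be an interval of integers. The tail sums of $J$
give $\frac12\langle\one_{I_0},\cL\one_{I_0}\rangle=1+\log|I_0|$. Since
$\la+\one_{I_0}\in\sH$, formula~\eqref{taylor} yields
$\sum_{I_0}\Phi_\la\ge-Ct$. If $I_0$ lies in the interior of $K_\la$, then
also $\la-\one_{I_0}\in\sH$, and $\sum_{I_0}\Phi_\la\le Ct$. Next, the
numbers $\epsilon(r)=\int_{r-1/2}^{r+1/2}\log|y|\,dy-L(r)$ are absolutely
summable, and the sum of $\rho_\la$ over any interval is $0$ or $\pm1$.
Hence
\[
\int_{a-1/2}^{a'+1/2}\Psi-\sum_{x\in I_0}\Phi_\la(x)
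=\sum_r\epsilon(r)\sum_{x\in I_0}\rho_\la(x-r)=O(1).
\]
With~\eqref{short} for the end pieces, this proves~\eqref{flat}.

In~\eqref{green} write $\int_KG\Psi=\int_0^\infty\int_{\{G>s\}}\Psi\,dy\,ds$.
We use~\eqref{flat} for $s\le3t$ and~\eqref{short} for $s>3t$. This gives
$\int_KG\Psi\ge-Ct^2$ for every $K$, and $\int_KG\Psi\le Ct^2$ for
$K=K_\la$. For $K=[-2T,2T]$ we have $\Psi_T=0$ on $K$ and $w\ge0$ outside
$K$. So $w\ge-Ct^2$ everywhere. For $K=K_\la$ we have $\Psi_T\ge0$, and
$w\le0$ outside $K$. So $w\le Ct^2$ everywhere. This is the first estimate.

As $w$ is $1$-Lipschitz, it follows that the primitive
$\mathrm{p.v.}\int w(y)(x-y)^{-1}dy$ of $\cA w$ is $O(t^3)$. Suppose that
$\la_1>2T+T^{1/3}t^2$ and let $I=[2T+T^{1/3}t^2,\la_1]$. Then
\[
c\,|I|\,T^{-1/3}t\le\int_I\Psi_T=\int_I\Psi-\int_I\cA w\le Ct^3,
\]
so $|I|\le CT^{1/3}t^2$. The same applies to $\ol\la$. Finally,
$|\la|-T^2=\int w=O(Tt^2)$.
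\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Lemma~\ref{reflect}(3) gives $\om_\la(x)\le\om_{\ol\la}(x-1)+1$, so
$\la_i\le\ol\la_i+1$ by~\eqref{strip}. The same holds for the maximal
partition $\ol\la$. With Lemma~\ref{reflect}(2) this proves (1). For (2) we
may assume that $n$ is large. Take $t$ from Lemma~\ref{interpolate}.
Proposition~\ref{rigid} gives $T=\sqrt n+O(t^2)$ and
$|\om_\la-\Omega_T|\le Ct^2$, and we have $|\partial_T\Omega_T|\le4/\pi$.
\end{proof}

\section{Theorems \ref{main1} and \ref{main2}}\label{sec12}

We begin by counting the partitions of small excess.

\begin{lemma}\label{count}
For large $t$, at most $\exp(CT^{2/3}t^{4/3})$ partitions satisfy
$\Delta_t\le t$.
\end{lemma}
\begin{proof}
By Proposition~\ref{rigid}, these diagrams are subsets of a square of side
$3T$. Suppose that they shatter a set of $r$ nodes, that is, they cut out
each of its subsets. These nodes have distinct contents $x_1<\dots<x_r$.
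Choose $\la$ containing exactly those of odd index and $\mu$ containing
exactly those of even index. Then $h_\la-h_\mu$ alternates in sign along
the $x_i$. By~\eqref{submod} and convexity,
\[
2t\ge\sum_{i<r}J(x_{i+1}-x_i)\ge\frac{(r-1)^3}{4(6T)^2}.
\]
So $r\le r_0:=CT^{2/3}t^{1/3}$. The Sauer--Shelah lemma~\cite{Sauer} states
that a family of subsets of an $m$-set which shatters no set of size
greater than $r_0$ has at most $\sum_{j\le r_0}\binom mj$ members. We apply
it with $m\le9T^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Part (1) is Proposition~\ref{ground}. For the rest we may assume that $n$
is large. We only use $T\le n+1$, so every relevant diagram lies in the
square of side $3(n+1)^2$. From $h(x)^2=\sum_{k\le h(x)}(2k-1)$ we get
\[
E_t(\la)=\sum_{(i,j)\in\la}\big(L(j-i)+2\min(i,j)-1-t\big)
-\sum J\big((j-i)-(j'-i')\big),
\]
where the last sum is over unordered pairs of nodes $(i,j),(i',j')$ of
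$\la$. This is a quadratic function of the indicator variables of the
nodes, with nonpositive quadratic coefficients. Being a diagram is a set of
implications between these variables. So minimizing $E_t$ is a minimum cut
problem of polynomial size~\cite{PR}, also when some variables are
prescribed.

We only use $t=\frac1k\log(A/B)$ with positive integers $k,A,B$ such that
$k$, $\log A$ and $\log B$ are $n^{O(1)}$. Then $kE_t(\la)$ is the logarithm
of a rational number with $n^{O(1)}$ digits. Hence values of $E_t$ can be
compared exactly, and distinct values differ by at least $\exp(-n^{O(1)})$.
Rounding the coefficients to $n^{O(1)}$ digits therefore gives an exact
minimizer in polynomial time.

We can also list all partitions with $\Delta_t=0$, or all those with
$\Delta_t\le t$. Decide the nodes one at a time, and abandon a branch when
the constrained minimum exceeds the threshold. Every surviving branch leads
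to an output, so the time is $n^{O(1)}$ per partition.

We now search along chords, as in~\cite{ES}. Start with $\alpha=\emptyset$
and a ground state $\beta$ at $T=n+1$. By the branching rule, adding a node
to $\beta$ multiplies $H$ by at most $|\beta|+1$, so
$n\le|\beta|\le e(n+1)^2$. Choose $t$ with $E_t(\alpha)=E_t(\beta)$ and
compute a ground state at $t$. If its value is smaller than $E_t(\alpha)$,
then its size lies strictly between $|\alpha|$ and $|\beta|$, by convexity
of the hull. In that case substitute it for $\alpha$ or $\beta$, keeping
$|\alpha|<n\le|\beta|$, and repeat. After $O(n^2)$ rounds, $\alpha$ and
$\beta$ are ground states at the same $t$.

List the ground states at this $t$. Their sizes are distinct, so there are
$O(n^2)$ of them, and $n$ is extremal if and only if it is one of these
sizes. In any case, the partition in Lemma~\ref{interpolate} has degree at
least $cn^{-1/8}b(\Sy_n)$. This proves (2). For (3), list the partitions
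with $\Delta_t\le t$. By Lemma~\ref{interpolate} they include all maximal
partitions of $n$. Since $T\sim\sqrt n$ by Proposition~\ref{rigid},
Lemma~\ref{count} gives the stated time bound.
\end{proof}

Theorem~\ref{main1}(1) follows from Theorem~\ref{main2}(1). For
Theorem~\ref{main1}(2) we need three lemmas, in which $t$ is large. Let
$\la$ be a self-conjugate maximal partition with $\Delta_t(\la)\le t$, for
example a ground state at $t$. Write $\om=\om_\la$ and
\[
\sigma(x)=\tfrac12\big(\om(x+1)-\om(x-1)\big).
\]
The function $\sigma$ is odd, and $\sigma(x)\in\{0,1\}$ for $x>0$ by
Lemma~\ref{reflect}(1). Call $x>0$ a \emph{step} if $\sigma(x)=1$, and let
$\nu(X)$ be the number of steps in $(0,X]$. Telescoping and
Proposition~\ref{rigid} give
\begin{equation}\label{steps}
\nu(X)=\Omega_T(X)-\Omega_T(0)+O(t^2).
\end{equation}
The first lemma says that the middle of the diagram is a long staircase.

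\begin{lemma}\label{stair}
If $\la$ is a self-conjugate maximal partition with
$\Delta_t(\la)\le\frac1{10}$, then $\om(x)=\om(0)$ for all even $x$ with
$|x|\le c\sqrt T\,t^{-5}$.
\end{lemma}
\begin{proof}
It suffices to show that every step $M\le\sqrt T$ satisfies
$M\ge c\sqrt T\,t^{-5}$. Put $D(x)=\frac12(\om(x+M)-\om(x-M))$. This
function is odd, it is nonnegative for $x>0$ by Lemma~\ref{reflect}(1), and
$D(1)=\sigma(M)=1$.

Let $X$ be an integer in $[\sqrt T,2\sqrt T]$. Apply
Lemma~\ref{exchange}(1) with $f=g=\la$, $\tau(x)=x+2M$, $s=0$ and
$S=(-M,X-M]$. Both competitors lie in $\sH$, because $\om\ge T$ everywhere.
After shifting the variables by $M$, we obtain
\[
-\tfrac15\le\sum_{x\in(0,X],\ y\notin(0,X]}J(x-y)D(x)D(y).
\]
The terms with $y\le0$ are nonpositive, and the term with $x=1$, $y=-1$ is
$-\log\frac43<-0.28$. Hence
\begin{equation}\label{cut}
\sum_{0<x\le X<y}J(y-x)D(x)D(y)\ge0.08 .
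\end{equation}
By Proposition~\ref{rigid}, $D(y)\le Ct^2+CM\min(1,y/T)$ for $y>0$. Treating
$y\le4\sqrt T$ and $y>4\sqrt T$ separately, we find for $0<x\le X$ that
\[
\sum_{y>X}J(y-x)D(y)\le\frac{Ct^2}{X+1-x}+\frac{CMt}{T}
\le\frac{Ct^2}{X+1-x}.
\]
Moreover $D(x)=\sum_{j=0}^{M-1}\sigma(x-M+1+2j)$, so
$\sum_{0<x\le2\sqrt T}D(x)\le M\nu(3\sqrt T)\le CMt^2$. Averaging
\eqref{cut} over $X$ now gives $0.08\le CMt^5/\sqrt T$.
\end{proof}

The other two lemmas provide cheap ways to enlarge a ground state.

\begin{lemma}\label{row}
Adding a node to the first row of a ground state at $t$ increases $E_t$ by
at most $CT^{-2/3}t^4$.
\end{lemma}
\begin{proof}
Use $\Psi$ and $w$ from~\eqref{Psi}, and put
$\Psi_1(z)=\Psi(z)+\log\frac{z-p_1+1}{z-p_1}$ for $z>p_1$. By~\eqref{rho},
$\Psi_1$ extends analytically to $z>p_2$, and
\[
\Psi_1'(z)=\sum_{i\ge2}\frac1{(z-p_i)(z-p_i+1)} .
\]
By~\eqref{kerov}, adding the node changes $E_t$ by $\Psi_1(p_1)$. If
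$p_1-p_2\ge2$, removing the last node of the first row changes $E_t$ by
$-\Psi_1(p_1-1)$. Both changes are nonnegative.

Let $z=\max(p_1,2T)+T^{1/3}$, $y=z-p_1$ and $r_i=p_1-p_i$. The support of
$w$ is at distance at least $T^{1/3}$ from $z$, so
Proposition~\ref{rigid} gives $|\cA w(z)|\le CT^{-1/3}t^2$ and
$\Psi_T(z)\le CT^{-1/3}t$. Thus $\Psi_1(z)$ and $1/y$ are both at most
$\eta:=CT^{-1/3}t^2$. Since $\Psi_1(p_1)\ge0$,
\[
\sum_{i\ge2}\frac{y}{r_i(r_i+y)}\le2\int_{p_1}^z\Psi_1'\le2\eta .
\]
The term $i=2$ is at least $1/r_2-1/y$. So $1/r_2\le3\eta$, and in
particular $r_2\ge2$. Therefore
\[
\Psi_1(p_1)\le\int_{p_1-1}^{p_1}\Psi_1'=\sum_{i\ge2}J(r_i)
\le2\sum_{i\ge2}\frac{y}{r_i(r_i+y)}\Big(\frac1{r_i}+\frac1y\Big)
\le16\eta^2. \qedhere
\]
\end{proof}

\begin{lemma}\label{cheap}
Let $\la$ be a ground state at $t$ and let $T^{2/3}\le\ell\le T^{3/4}$.
There are at least $c\ell^2/(Tt^2)$ odd integers $k$ with
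$0<k\le C\sqrt T$ for which some partition of $|\la|+k$ has excess at most
$Ct^4(\ell^2T^{-2}+T^{-2/3})$.
\end{lemma}
\begin{proof}
For an integer $X\in[\ell,2\ell]$, replace $\om(x)$ by $\om(x+2)$ for
$0\le x<X$. Since $\om(-1)=\om(1)$, the result is the profile of a
partition $\la^X\supset\la$ of size $|\la|+\nu(X)$. Apply
Lemma~\ref{exchange}(1) with $f=g=\la$, $\tau(x)=x+2$, $s=0$ and $S=[0,X)$.
The first competitor is $\la^X$, and the second lies in $\sH$. As
$\sigma(y)\le0$ for $y\le0$, we get
\[
\Delta_t(\la^X)\le\sum_{0<x\le X<y}J(y-x)\sigma(x)\sigma(y).
\]

Let $q=C_1t^2T/\ell$, with $C_1$ a large absolute constant.
By~\eqref{steps}, every interval of length $q$ in $[\ell,2\ell]$ contains at
least one and at most $Ct^2$ steps. So it contains an integer $X$ at
distance at least $cT/\ell$ from all steps. For such an $X$, \eqref{steps}
gives
\[
\sum_{0<x\le3\ell,\ x\ne X}\frac{\sigma(x)}{|x-X|}\le\frac{Ct^2\ell}{T},
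\qquad \sum_{y>3\ell}\frac{\sigma(y)}{y^2}\le\frac{Ct}{T},
\qquad \nu(X)\le\frac{C\ell^2}{T}.
\]
For $y\le3\ell$ we use $J(y-x)\le1/((X-x)(y-X))$, and for $y>3\ell$ we use
$J(y-x)\le C/y^2$. This yields $\Delta_t(\la^X)\le Ct^4\ell^2/T^2$.

Divide $[\ell,2\ell]$ into intervals of length $q$ and choose such an $X$
in every second one. The numbers $\nu(X)$ are then distinct. When $\nu(X)$
is even, also add a node to the first row of $\la^X$. By~\eqref{submod} and
Lemma~\ref{row}, this raises the excess by at most $CT^{-2/3}t^4$. We obtain
at least $c\ell/q$ odd values of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(2)]
Let $N$ be large. Choose a ground state $g_0$, at some $t_0$, with
$N\le|g_0|<N+\sqrt{2N}$. Then $T_0=e^{t_0}\sim\sqrt N$. Put
$\delta=1/(30T_0)$, and let $g_j$ be a ground state at $t_0+j\delta$ for
$1\le j\le4$. These are supported in $[-3T_0,3T_0]$ by
Proposition~\ref{rigid}. By Lemma~\ref{compare}, they increase with $j$,
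and $g_4\setminus g_0$ consists of removable nodes of $g_4$. Hence
$|g_4|\le N+2\sqrt{2N}+O(1)$ and $g_4(0)\le g_0(0)+1$. So for $j=1$ or
$j=3$ we have $g_{j-1}(0)=g_{j+1}(0)$. Fix this $j$ and write
\[
t=t_0+j\delta,\qquad g=g_j,\qquad g_\pm=g_{j\pm1},\qquad d=g(0)=g_\pm(0).
\]

We claim that every self-conjugate maximal partition $\mu$, of any size,
with $h_\mu(0)\ne d$ satisfies
\begin{equation}\label{gap}
\Delta_t(\mu)\ge\gamma:=c\,T^{-1/2}t^{-5}.
\end{equation}
We may assume that $\Delta_t(\mu)\le\frac1{10}$. Then Lemma~\ref{stair}
applies to $\mu$, and it applies to $g_\pm$ at $t\pm\delta$.

Suppose that $h_\mu(0)>d$. Then $\mu\setminus g_+$ has a node of every even
content $x$ with $|x|\le c\sqrt T\,t^{-5}$. As $g_+$ minimizes
$E_{t+\delta}$, inequality~\eqref{submod} gives
$E_{t+\delta}(\mu\wedge g_+)\le E_{t+\delta}(\mu)$. Therefore
\[
\Delta_t(\mu)\ge E_t(\mu)-E_t(\mu\wedge g_+)\ge\delta\,|\mu\setminus g_+|
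\ge c\,T^{-1/2}t^{-5}.
\]
If $h_\mu(0)<d$, then likewise
$E_{t-\delta}(\mu\vee g_-)\le E_{t-\delta}(\mu)$, and
$\Delta_t(\mu)\ge\delta|g_-\setminus\mu|\ge cT^{-1/2}t^{-5}$. This
proves~\eqref{gap}.

Apply Lemma~\ref{cheap} to $g$ with $\ell=c_1T^{3/4}t^{-9/2}$, where $c_1$
is a small constant. We obtain at least $c\sqrt T\,t^{-11}$ odd integers
$k$ with $0<k\le C\sqrt T$ such that some partition of $n=|g|+k$ has excess
less than $\gamma$. Every maximal partition $\mu$ of such an $n$ then has
excess less than $\gamma$. If $\mu$ were self-conjugate, then
\[
h_\mu(0)\equiv n\not\equiv|g|\equiv d\pmod2,
\]
contradicting~\eqref{gap}. Thus $b(\Al_n)=b(\Sy_n)$. All these $n$ lie in
$[N,N+3\sqrt N]$, and $T\sim\sqrt N$, so the theorem follows.
\end{proof}

\section{Theorem \ref{main4}}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{main4}]
Let $n$ be large and take $t$ from Lemma~\ref{interpolate}, so that
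$T\sim\sqrt n$. Part (2) is immediate from Lemma~\ref{count}.

For (1), let $\la$ be a maximal partition of $n$. For integers $x\ge0$ we
have $h_\la(x)=\#\{i:p_i>x\}$. For $0<y\le T$, the quantity
$\Omega_T(2T-y)-(2T-y)$ has order $y^{3/2}T^{-1/2}$. Take
$y=C_2T^{1/3}t^{4/3}$ with $C_2$ a large constant. By
Proposition~\ref{rigid}, we have $p_1>2T-y$, while at most $Ct^2$ of the
$p_i$ exceed $2T-2y$. Hence there is $k\le Ct^2$ with
\[
\la_k-\la_{k+1}\ge q:=cT^{1/3}t^{-2/3},\qquad p_k>2T-2y .
\]
By Theorem~\ref{main3}(1), also $\ol\la_k-\ol\la_{k+1}\ge q-2$. For
$|j|\le q/4$, we may therefore add $j$ to each of the first $k$ rows and
subtract $j$ from each of the first $k$ columns. Call the resulting
partition $\la^{(j)}$; it has size $n$.

Apply Lemma~\ref{exchange}(1) with $f=g=\la^{(j)}$, $\tau(x)=x-1$ and
$s=1$. Let $p_i$ and $\ol p_i$ now refer to $\la^{(j)}$ and its conjugate.
Then $D$ is the indicator function of $\{p_i\}$, and $1-D$ is that of
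$\{1-\ol p_i\}$. Take
\[
u=\one_{\{p_1,\dots,p_k\}}-\one_{\{1-\ol p_1,\dots,1-\ol p_k\}},
\]
so that the two competitors are $\la^{(j+1)}$ and $\la^{(j-1)}$. The
function $W=D-u$ takes the values $0$ and $1$. It is $0$ to the right of
$p_{k+1}$ and $1$ to the left of $1-\ol p_{k+1}$. So at each of the $2k$
points $x$ in the support of $u$ we have $0<-u(x)\cL W(x)\le C/q$. It
follows that
\[
0<E(\la^{(j+1)})-2E(\la^{(j)})+E(\la^{(j-1)})\le\eta:=Cn^{-1/6}\log^3n .
\]
Since $E(\la^{(j)})$ is smallest at $j=0$, it is strictly increasing for
$j\ge1$, and $E(\la^{(j)})-E(\la)\le j^2\eta$. Thus
$\la^{(1)},\dots,\la^{(m)}$ have distinct degrees, all at least
$e^{-m^2\eta}b_1$, and so $b_m\ge e^{-m^2\eta}b_1$. Finally, at least one of
$\la$ and $\la^{(1)}$ is not self-conjugate, whence
$b(\Al_n)\ge e^{-\eta}b(\Sy_n)$.
\end{proof}

\end{document}
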